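# Families of Monopoles, Symplectic Surfaces, and the Symplectic Cone of a Lefschetz Fibration

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

On a Kähler surface the irreducible solutions of the Seiberg–Witten equations are divisors [W], [OT], and Riemann–Roch produces them. If an integral class $A$ of type $(1,1)$ satisfies
$$\chi(A):=\tfrac14(e+\sigma)+\tfrac12(A^2-K\cdot A)\ \ge\ 1,$$
then $A$ or $K-A$ is effective. Here $e$ is the Euler number, $\sigma$ the signature and $K$ the canonical class.

Taubes [T2] extended the first statement to symplectic 4-manifolds. The second has a symplectic counterpart when $b_+=1$, where wall crossing replaces Riemann–Roch. This is the basis of the results of McDuff [M2] and Li–Liu [LL1] on symplectic surfaces and the symplectic cone.

For $b_+>1$ the method breaks down, since only finitely many classes have non-zero invariant. Donaldson's theorem [D1] gives surfaces in high multiples of a fixed symplectic class, but it does not reach classes near the light cone $\{A^2=0\}$. The symplectic cone is known for several families with $K^2=0$ [Ge], [DL], [FV]. Li [Li] asked whether, on a minimal Kähler surface of general type, it contains every class with $\alpha^2>0$ and $K\cdot\alpha>0$. For the classes which tame a complex structure, see [Dr], [LN].

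In this paper we recover the picture for $b_+=1$, with no condition on $b_+$, near the fibre class of a Lefschetz fibration.

**Theorem 0.1.** *Let $f:(X,\omega)\to B$ be a symplectic Lefschetz fibration with irreducible fibres of genus $g\ge2$, and let $F$ be the fibre class. There is an open cone $U\subset H^2(X,\mathbb R)$ containing $F$ such that:*

*i) Every integral class $A\in U\setminus\mathbb RF$ with $\chi(A)\ge1$ is represented by an embedded $\omega$-symplectic surface, possibly disconnected.*

*ii) Every class $\alpha\in U$ with $\alpha^2>0$ contains a symplectic form deformation equivalent to $\omega$.*

By Donaldson's theorem on pencils, the result applies to a blow-up of every closed symplectic 4-manifold. For Kähler surfaces it removes the condition on the Hodge type from the Riemann–Roch existence statement, for classes in $U$. It also shows that the adjunction inequality is sharp for all classes in i).

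Part ii) answers Li's question near $F$. We do not settle the question globally. Some restriction like $A\in U$ is necessary in i), and ii) is false in genus one (Section 5). For pencils of high degree, ii) is close to packing stability [Bi], [BHO].

The proof replaces the holomorphic 2-forms of a Kähler surface by closed 2-forms which vanish on the fibres. From these we build a disc of symplectic forms, of dimension $b_+-1$, on whose boundary the fibres have *negative* area. Wall crossing then forces a monopole somewhere over the disc. The associated almost complex structures are all close to a fibred one, and this controls the resulting curves.

Seiberg–Witten theory over families of symplectic forms goes back to Kronheimer [Kr] and Li–Liu [LL2]. Our disc plays the part of the twistor families of Bryan–Leung [BL] and of their generalization by Lee [Le], which need a complex structure.

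## 1. Lefschetz fibrations and forms vanishing on the fibres

We identify homology and cohomology by Poincaré duality, put $b:=b_+(X)$, and fix a norm $\|\cdot\|$ on $H^2(X,\mathbb R)$.

**Definition 1.1.** A *symplectic Lefschetz fibration* is a smooth map $f$, with connected fibres, from a closed connected symplectic 4-manifold $(X,\omega)$ onto a closed oriented surface $B$, such that:

- the critical set $Z$ is finite and $f|_Z$ is injective;
- near each point of $Z$ there are oriented complex coordinates, tamed by $\omega$, in which $f=z_1z_2$;
- $\omega$ is positive on the fibres away from $Z$.

The fibres are *irreducible* if all vanishing cycles are non-separating.

The forms constructed by Thurston [Th] and Gompf [GS] are of this kind. From now on $f$ is as in Theorem 0.1, so that $K\cdot F=2g-2>0$.

Fix an $\omega$-tame almost complex structure $J_0$ which is standard near $Z$ and preserves the tangent planes of the fibres. Fix an area form $v_B$ of total area 1 on $B$, and put $\xi:=f^*v_B$. The form $\xi$ represents $F$ and satisfies $\xi^2=0$. It is a semi-positive $(1,1)$-form for $J_0$, and off $Z$ it vanishes only on those complex lines which are tangent to a fibre.

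A closed 2-form $\psi$ is *admissible* if it vanishes near $Z$ and its restriction to every fibre is zero. Then $\xi\wedge\psi=0$.

We write $f_*$ for integration along the fibres. It sends 4-forms vanishing near $Z$ to smooth 2-forms on $B$. All linear maps constructed in this section are continuous in the $C^\infty$-topology, and the forms they produce vanish on a fixed neighbourhood of $Z$. They can therefore be applied to smooth families.

**Lemma 1.2.** *Every class in $F^\perp$ has an admissible representative, which can be chosen to depend linearly on the class.*

**Proof:** Cover $B$ by small discs $B_i$. Choose a subordinate partition of unity $\rho_i$ which is locally constant near $f(Z)$. The set $f^{-1}(B_i)$ retracts onto an irreducible fibre, so its second homology is generated by $F$. Hence a closed form $\psi_0$ with $[\psi_0]\cdot F=0$ has a primitive $\lambda_i$ there. The form
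$$\psi_0-d\Big(\sum\rho_i\lambda_i\Big)=-\sum d\rho_i\wedge\lambda_i$$
is admissible. Apply this to a basis of $F^\perp$. ∎

**Lemma 1.3.** *Let $N_0$ be a neighbourhood of $Z$. If a 4-form $\Theta$ vanishes on $N_0$ and $f_*\Theta=0$, then $\Theta=\xi\wedge d\lambda$ for a 1-form $\lambda$ which vanishes near $Z$ and depends linearly on $\Theta$.*

**Proof:** Every point of $B$ lies in a disc $B_i$ with the following property. There is a fibre-preserving embedding $\bar B_i\times S\to X\setminus Z$, with $S$ a compact *connected* surface, whose interior contains $f^{-1}(B_i)\setminus N_0$. At a critical value take for $S$ the singular fibre minus a small neighbourhood of the node. It is connected by irreducibility.

Over $B_i$ write $\Theta=\xi\wedge\Theta_z$ with $z\in B_i$. The 2-forms $\Theta_z$ have compact support in the interior of $S$ and integral zero. A fixed linear choice of compactly supported primitives solves the problem over $B_i$. These local solutions can be glued by a partition of unity $\rho_i$ on $B$, because $\xi\wedge d\rho_i=0$. ∎

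The next lemma is the main use of the hypothesis $g\ge 2$. The relation between volume and the cup product on $H^1$ of the fibre is familiar from the theory of the flux homomorphism [KoM]. Inverting a linearized equation along an immersion is a device of Nash and Gromov [Gr].

**Lemma 1.4.** *There are an exact admissible form $\Xi$, and a linear map $P$ from 2-forms of integral zero on $B$ to exact admissible forms, such that*
$$f_*(\Xi^2)=0,\qquad f_*(\Xi\wedge P\mu)=\mu .$$

**Proof:** Let $\mathcal H$ be the flat bundle over $B\setminus f(Z)$ with fibres $H^1(f^{-1}(z),\mathbb R)$. It has a connection $\nabla$ and the parallel symplectic form $\langle a,a'\rangle:=-\int a\wedge a'$.

Over a disc $\Delta$ around a critical value, the single-valued flat sections form the space $I$ of classes which vanish on the vanishing cycle. We have $I=H^1(f^{-1}(\Delta),\mathbb R)$. So these sections are represented by closed 1-forms on $f^{-1}(\Delta)$ vanishing near $Z$.

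Fix a smaller closed disc $\Delta'\subset\Delta$ around each critical value. Call a section $u$ of $\mathcal H$ *good* if near each $\Delta'$ it is given by a smooth map to $I$. Using a fixed partition of unity, write a good section as a finite sum $u=\sum u_j[a_j]$. Here $a_j$ is a fixed closed 1-form over a disc, vanishing near $Z$, and $u_j$ is a function supported in that disc and depending linearly on $u$. Then
$$\psi_u:=d\Big(\sum u_ja_j\Big)=\sum du_j\wedge a_j$$
is exact and admissible. For two good sections we have
$$f_*(\psi_u\wedge\psi_v)=\langle\nabla u\wedge\nabla v\rangle=-d\langle\nabla u,v\rangle. \tag{1}$$

*Step 1.* We construct a good section $u$ with $\langle\nabla u\wedge\nabla u\rangle=0$ and the following two properties.

(a) The map $\nabla u:TB\to\mathcal H$ is injective outside a finite set $Y\supset f(Z)$.

(b) Near each point of $Y$ there are coordinates $(x,y)$ and a flat section $e_1'$ with $\langle u,e_1'\rangle=x$.

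At a critical value let $e_2\neq0$ be the dual of the vanishing cycle. Since $g\ge2$, the space $I=e_2^\perp$ contains $e_1,e_1'$ with $\langle e_1,e_1'\rangle=1$. On $\Delta$ put $u=xe_1+ye_2$.

At any further point of $Y$ we use the open Whitney umbrella [Gi]
$$u=xe_1+\tfrac23y^3e_1'+y^2e_2+xy\,e_2', \tag{2}$$
or its image under $y\mapsto-y$. Here $e_1,e_1',e_2,e_2'$ belong to a flat symplectic basis. All these local models are isotropic and satisfy (a) and (b).

Let $B^\circ$ be the complement of small discs around the points of $Y$. We claim that, for suitable $Y$, the derivative $\nabla u$ extends from the boundary to an isotropic monomorphism $TB^\circ\to\mathcal H$.

The isotropic monomorphisms $\mathbb R^2\to\mathbb R^{2g}$ form a space homotopy equivalent to $\mathrm U(g)/\mathrm U(g-2)$. For $g\ge3$ it is simply connected, and we take $Y=f(Z)$. For $g=2$ there is one integer obstruction, measured by the winding number of the complex determinant. For (2) we have
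$$\det\nolimits_{\mathbb C}(\partial_xu,\partial_yu)=2y+2y^3+ix,$$
with winding number $-1$. The mirror image has winding number $+1$. Inserting finitely many umbrellas therefore removes the obstruction.

Now $\mathcal H\times\mathbb R$ is a flat bundle of contact manifolds, with contact form $d\tau-\langle u,du\rangle$. The local models lift to it, since the form $\langle u,\nabla u\rangle$ is closed on each disc.

We use the relative h-principle for isotropic and Legendrian immersions ([Gr, §3.4], [EM, Chapters 14 and 16]): *a formal isotropic immersion of a surface into a contact manifold of dimension at least 5, genuine near a closed subset, is homotopic relative to that subset to a genuine one.*

Apply it successively near the cells of a fine triangulation of $B^\circ$, over which the flat bundle is trivial. The contact planes project isomorphically to $\mathcal H$. So the $\mathcal H$-component of the resulting section is the required $u$. Put $\Xi:=\psi_u$.

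*Step 2.* Let $\int_B\mu=0$. Near each point of $Y$ solve $dx\wedge dk=\mu$ by integration in $y$. By (b), the section $ke_1'$ satisfies $\langle\nabla u\wedge\nabla(ke_1')\rangle=\mu$.

Cutting off these sections gives a good section $v'$ for which
$$\mu':=\mu-\langle\nabla u\wedge\nabla v'\rangle$$
vanishes near fixed closed discs around $Y$, including the discs $\Delta'$. By (1), $\mu'$ has integral zero. Hence $\mu'=-d\gamma$, where $\gamma$ vanishes near the same discs and is chosen linearly in $\mu'$.

By (a), the bundle map $v\mapsto\langle\nabla u,v\rangle$ from $\mathcal H$ to $T^*B$ is surjective off $Y$. A fixed splitting gives a good section $v''$ with $\langle\nabla u,v''\rangle=\gamma$. Then $P\mu:=\psi_{v'+v''}$ has the required property. ∎

**Proposition 1.5.** *Let $D\subset F^\perp$ be a closed ball in a linear subspace, and let $\delta>0$. There is a smooth family of admissible forms $\psi_s$, $s\in D$, with $[\psi_s]=s$ and*
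$$f_*(\psi_s^2)\ \ge\ (s^2-\delta)\,v_B .$$

**Proof:** Let $\psi_s^0$ be given by Lemma 1.2, and put
$$\psi_s^1:=\psi_s^0-Pf_*(\Xi\wedge\psi_s^0).$$
This is defined because $\Xi$ is exact, and it satisfies $f_*(\Xi\wedge\psi_s^1)=0$. The form $\mu_s:=s^2v_B-f_*\big((\psi^1_s)^2\big)$ has integral zero. For $R>0$ set
$$\psi_s:=\psi_s^1+R\,\Xi+\frac1{2R}P\mu_s .$$
By Lemma 1.4,
$$f_*(\psi_s^2)=s^2v_B+\frac1Rf_*(\psi_s^1\wedge P\mu_s)+\frac1{4R^2}f_*\big((P\mu_s)^2\big).$$
It suffices to take $R$ large. ∎

## 2. A disc of symplectic forms

Choose a real class $h$ with $h\cdot F=1$ and $h^2=0$. The orthogonal complement of $F$ and $h$ contains a positive definite subspace $V$ of dimension $b-1$. Let $D$ be its closed unit ball, and put
$$c(s):=\tfrac14(1-2s^2),\qquad s\in D.$$
Then $2c(s)+s^2=\frac12$ on $D$, and $c=-\frac14$ on $\partial D$.

**Proposition 2.1.** *Let $\mathcal N$ be a $C^0$-neighbourhood of $J_0$. For all small $t>0$ there is a smooth family of symplectic forms $\Omega_s$, $s\in D$, with compatible almost complex structures $J_s\in\mathcal N$, such that*
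$$[\Omega_s]=F+ts+t^2c(s)\,h .$$

**Proof:** Take $\psi_s$ from Proposition 1.5 with $\delta=\frac14$. Let $\eta$ be a closed form in the class $h$ which vanishes near $Z$. Let $\kappa$ be an exact form which is the standard Kähler form near $Z$. For $\varepsilon>0$ put
$$\Theta_s:=2\xi\wedge\big(c(s)\eta+\varepsilon\kappa\big)+\psi_s^2 .$$
We first redistribute this 4-form along the fibres so as to make it positive.

Choose small neighbourhoods $N_0\Subset N_1$ of $Z$. We require that on $N_1$ the structure $J_0$ is standard, $\kappa$ is Kähler, and $\eta=\psi_s=0$. Let $\zeta\ge0$ be a function supported in $N_1$ and equal to 1 near $\bar N_0$. Let $\nu$ be a 4-form which vanishes on $\bar N_0$, is positive elsewhere, and satisfies $f_*\nu=v_B$.

Define smooth functions $q_s$ on $B$ by
$$q_sv_B:=f_*(\Theta_s-2\varepsilon\zeta\,\xi\wedge\kappa)=2c(s)v_B+f_*(\psi_s^2)+2\varepsilon f_*\big((1-\zeta)\xi\wedge\kappa\big).$$
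The first two terms on the right add up to at least $\frac14v_B$. Fix $\varepsilon$ so small that $q_s>0$ for all $s$. Then
$$\nu_s:=2\varepsilon\zeta\,\xi\wedge\kappa+(q_s\circ f)\,\nu$$
is positive on $X\setminus Z$.

The difference $\nu_s-\Theta_s$ vanishes on $N_0$ and has fibre integral zero. By Lemma 1.3 it equals $2\xi\wedge d\lambda_s$, where $\lambda_s$ vanishes on a fixed open neighbourhood $N\subset N_0$ of $Z$. Set
$$\Omega_s:=\xi+t\,\psi_s+t^2\big(c(s)\eta+\varepsilon\kappa+d\lambda_s\big).$$
This form is closed and lies in the required class. On $N$ it is the Kähler form $\xi+t^2\varepsilon\kappa$. Since $\xi^2=\xi\wedge\psi_s=0$, we have
$$\Omega_s^2=t^2\nu_s+O(t^3).$$
For small $t$ this is positive on the compact set $X\setminus N$, for all $s$.

It remains to find $J_s$. An almost complex structure inducing the given orientation is the same as an oriented plane field in $\Lambda^2$ on which the wedge product is positive definite, namely its bundle of anti-invariant forms. Let $\Lambda_0$ be the plane field of $J_0$, and let $\vartheta$ be a positive $(1,1)$-form for $J_0$. Put
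$$\Lambda_s:=\Big\{\gamma-\frac{\gamma\wedge\Omega_s}{\vartheta\wedge\Omega_s}\,\vartheta\ :\ \gamma\in\Lambda_0\Big\}.$$
On $N$ this is $\Lambda_0$. On $X\setminus N$ the numerator is $O(t)$, because $\gamma\wedge\xi=0$, while the denominator is bounded below.

Thus $\Lambda_s$ defines an almost complex structure $J_s=J_0+O(t)$. The form $\Omega_s$ is orthogonal to $\Lambda_s$, so it has type $(1,1)$. It is definite because $\Omega_s^2>0$, and positive because it is so on $N$. ∎

## 3. Monopoles over the disc

Let $\Omega_s$ be as in Proposition 2.1, and let $J_s$ be any smooth family of compatible almost complex structures. We use the associated metrics and canonical $\mathrm{Spin}^c$-structures.

Let $E$ be a Hermitian line bundle with $c_1(E)=A$. The unknowns are a unitary connection $a$ in $E$ and a spinor $(\varphi,\beta)\in A^0(E)\oplus A^{02}(E)$. With Taubes' perturbation $r\ge0$, the Seiberg–Witten equations read
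$$\left\{\begin{array}{rcl}
\bar\partial_a\varphi+\bar\partial_a^*\beta&=&0\\[2pt]
F_a^{02}&=&\frac12\,\bar\varphi\,\beta\\[2pt]
i\Lambda F_a&=&\frac12\,(r-|\varphi|^2+|\beta|^2).
\end{array}\right.\tag{$SW_{s,r}$}$$
The Dirac operator in the first equation has complex index $\chi(A)$. Reducible solutions count as solutions throughout.

The following estimates are due to Witten [W] and Taubes [T1]. We recall the proof to exhibit their uniformity.

**Lemma 3.1.** *There are constants $r_0$ and $M_0$, independent of $s$ and $E$, with the following property. Suppose that $(SW_{s,r})$ has a solution.*

*i) If $r\ge r_0$, then $A\cdot[\Omega_s]\ge0$.*

*ii) If $r\le r_0$ and $A^2\ge0$, then $\|A\|\le M_0$.*

**Proof:** i) We use three identities:
$$\bar\partial_a^2\varphi=F_a^{02}\varphi+N_s(\partial_a\varphi),\qquad 2\bar\partial_a^*\bar\partial_a\varphi=\nabla_a^*\nabla_a\varphi-i\Lambda F_a\,\varphi,\qquad\int_X i\Lambda F_a=2\pi A\cdot[\Omega_s].$$
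Here $N_s$ is given by the Nijenhuis tensor. Pairing the Dirac equation with $\bar\partial_a\varphi$ and inserting the two curvature equations gives
$$\|\nabla_a\varphi\|^2+\frac12\int_X\Big((r-|\varphi|^2)^2+r|\beta|^2+|\varphi|^2|\beta|^2\Big)\le C\|\nabla_a\varphi\|\,\|\beta\|+2\pi r\,A\cdot[\Omega_s].$$
The constant $C$ depends only on $\sup_s|N_s|$. Take $r_0=C^2+1$.

ii) The Weitzenböck formula and the maximum principle bound the spinor pointwise in terms of $r_0$ and the geometry of the family. Hence $F_a^+$ is bounded, and so is the self-dual part $A^+$ of $A$. Since $A^2\ge0$, the anti-self-dual part is bounded as well. ∎

The next argument is the wall crossing argument for families, cf. [LL2].

**Proposition 3.2.** *There are an open cone $U_1\ni F$ and a constant $M$ with the following property. Suppose $A\in U_1$, $\|A\|>M$ and $\chi(A)\ge1$. Then for every sufficiently large $R$ there is an $s\in D$ for which $(SW_{s,R})$ has a solution.*

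**Proof:** Let $P_s$ be the span of $[\Omega_s]$ and the classes $v-t(s\cdot v)h$, $v\in V$. The latter are orthogonal to $[\Omega_s]$ and have square $v^2$. So $P_s$ is a maximal positive subspace. In particular the null class $F$ is not orthogonal to $P_s$. Moreover $F\cdot[\Omega_s]=-t^2/4$ on $\partial D$.

We can therefore choose a convex open cone $U_1\ni F$ and $c_0>0$ such that every $A\in U_1$ satisfies
$$K\cdot A\ge c_0\|A\|,\qquad A\cdot[\Omega_s]<0\ \ (s\in\partial D),\qquad A\notin P_s^\perp\ \ (s\in D). \tag{3}$$
Take $M\ge M_0$ so large that the hypotheses on $A$ imply $A^2>0$.

Put $Q:=D\times[0,R]$, a ball of dimension $b$. Suppose that there is no solution over $D\times\{R\}$. By Lemma 3.1 and (3), there is then no solution over $\partial Q$.

*The reducible solutions.* Let $H_s^+$ be the space of classes of self-dual harmonic forms. A reducible solution exists at $(s,r)$ if and only if the linear form
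$$w(s,r):H^+_s\to\mathbb R,\qquad y\mapsto\big(r[\Omega_s]-8\pi A\big)\cdot y$$
vanishes. We claim that $w$ has degree $\pm1$ relative to $\partial Q$ when $R$ is large.

The maximal positive subspaces containing $[\Omega_s]$ form a contractible space, so we can deform $H_s^+$ to $P_s$ through such subspaces. After that we deform $A$ to $F$ along a segment. No zero appears on $\partial Q$ during these deformations:

- On $\partial D\times[0,R]$ and on $D\times\{R\}$, the value of $w$ on $[\Omega_s]$ stays positive.
- On $D\times\{0\}$ we use $A^2>0$ during the first deformation, and (3) during the second.

At the end, $w$ has the components
$$w\big([\Omega_s]\big)=t^2\big(\tfrac r2-8\pi c(s)\big),\qquad w\big(v-t(s\cdot v)h\big)=8\pi t\,(s\cdot v).$$
The only zero is $(s,r)=(0,4\pi)$, and it is non-degenerate. This proves the claim.

*The cobordism.* Fix a connection $a_0$, and allow only connections $a$ for which $a-a_0$ is coexact. The remaining gauge group is $S^1$. Put $k:=\chi(A)-1\geq 0$, choose points $p_1,\dots,p_k\in X$, and add the equations $\varphi(p_j)=0$.

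With $(s,r)\in Q$ as further unknowns, we obtain, after Sobolev completion, an $S^1$-equivariant Fredholm problem of index
$$b-b+2\chi(A)-2k=2 .$$
Here $-b$ is the index of $d^+$ on coexact forms. The zero set is compact by the usual compactness theorem, and it lies over the interior of $Q$. Its fixed points correspond bijectively to the zeros of $w$.

Make three small equivariant perturbations:

1. Add a self-dual form depending on $(s,r)$ to the curvature equations, so that the zeros of $w$ become non-degenerate. By the claim, their number is odd.
2. Near each fixed point, add a complex linear operator of finite rank to the pair formed by the Dirac operator and evaluation at the $p_j$, so that it becomes surjective. Its kernel is then a complex line.
3. Achieve transversality on the locus where $S^1$ acts freely.

A Fredholm map is proper on a closed neighbourhood of a compact set. So the zero set remains compact and stays away from $\partial Q$. Its quotient by $S^1$ is a compact 1-manifold with exactly one boundary point for each fixed point. The number of boundary points is odd, which is impossible. ∎

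## 4. Pseudo-holomorphic curves and symplectic surfaces

By a *$J$-curve* we mean the image of a non-constant simple $J$-holomorphic map from a closed connected Riemann surface. We use Taubes' compactness theorem in the following form.

**Theorem 4.1** (Taubes). *Suppose $s_n\to s$ and $r_n\to\infty$, and suppose that each $(SW_{s_n,r_n})$ has a solution in the fixed bundle $E$. Then $A=\sum m_iC_i$, with distinct $J_s$-curves $C_i$ and integers $m_i\ge1$.*

For a constant sequence $s_n$ this is [T2, Theorem 1.3]. The constants in its proof depend only on $A\cdot[\Omega_s]$ and on bounds for the metric and the symplectic form. They are therefore uniform over a compact family, which gives the usual version with parameters stated above; cf. [Kr], [LL2].

To control the components of negative square, we use that $J_s$ is close to $J_0$.

**Lemma 4.2.** *Let $W$ be an open cone containing $F$. There are $\varepsilon>0$ and a $C^0$-neighbourhood $\mathcal N$ of $J_0$ such that, for $J\in\mathcal N$, every $J$-curve $C$ whose class is not in $W$ satisfies $F\cdot C\ge\varepsilon\|C\|$.*

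**Proof:** Otherwise there are $J_n\to J_0$ and $J_n$-curves $C_n\notin W$ with $F\cdot C_n\le\|C_n\|/n$. The $J_n$ are uniformly tamed by $\omega$, so the classes $C_n/([\omega]\cdot C_n)$ are bounded. Pass to a subsequence with limit $x$. Then $[\omega]\cdot x=1$ and $F\cdot x\le0$.

Let $\psi$ be admissible and let $\delta>0$. On the compact space of $J_0$-complex tangent lines we have $\xi\ge0$, and $\psi=0$ wherever $\xi=0$. So there is a constant $C_\delta>0$ such that
$$|\psi|<\delta\,\omega+C_\delta\,\xi$$
on all these lines. For large $n$ the same inequality holds on the $J_n$-complex lines.

Integrating over $C_n$ and passing to the limit gives $|[\psi]\cdot x|\le\delta$. By Lemma 1.2, $x$ is orthogonal to $F^\perp$. Hence $x$ is a positive multiple of $F$, and $C_n\in W$ for large $n$. This is a contradiction. ∎

The next lemma is a variant of the usual smoothing of reducible curves, cf. [LU].

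**Lemma 4.3.** *Let $J$ be tamed by a symplectic form $\omega'$. Let $A=\sum m_iC_i$, with distinct $J$-curves $C_i$ and $m_i\geq 1$, and suppose that $A\cdot C_i\ge0$ for all $i$. Then $A$ is represented by an embedded $\omega'$-symplectic surface whose components all have non-negative square.*

**Proof:** After a small perturbation of $J$ and of the curves, $C:=\bigcup C_i$ is immersed and has only transverse double points ([M1], [LU, §3]). Mark $A\cdot C_i$ smooth points on each $C_i$.

Around each node and each marked point choose a small bidisc with coordinates $(z,w)$, in which $C$ is $\{zw=0\}$ or $\{w=0\}$ respectively. Choose the coordinates complex linear for $J$ at the centre. Their complex structure is then tamed by $\omega'$. Complete the bidiscs, by normal disc bundles, to a regular neighbourhood $T$ of $C$.

The divisor $\sum m_iC_i$ defines a complex line bundle $L$ on $T$ and a section $\varsigma$ of $L$. In the bidiscs $\varsigma$ is $z^{m_i}w^{m_j}$ or $w^{m_i}$. The degree of $L$ on $C_i$ is $A\cdot C_i$. Hence $L$ has a section $\tau$ which equals $1$ near the nodes, equals $z$ near the marked points, and has no other zero on $C$.

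For small $\epsilon>0$ consider the compact set
$$\Sigma:=\{\varsigma=\epsilon\tau\}.$$
Near the nodes and the marked points it is the smooth complex curve $z^{m_i}w^{m_j}=\epsilon$ or $w^{m_i}=\epsilon z$. Over the rest of $C_i$ it consists locally of $m_i$ disjoint sheets, which converge to $C_i$ in $C^1$ as $\epsilon\to0$. Thus $\Sigma$ is an embedded symplectic surface in the class $A$.

Each component $\Sigma'$ is homologous to a non-negative combination of the $C_i$. Therefore $\Sigma'\cdot\Sigma'=A\cdot\Sigma'\ge0$. ∎

**Proof of Theorem 0.1:** Consider the set
$$\Gamma:=\{C\text{ integral}\ :\ C^2<0,\ K\cdot C<b\}.$$
Since $K\cdot F>0$, a small cone around $F$ contains only finitely many elements of $\Gamma$. None of them is proportional to $F$. So there is an open cone $W\ni F$ disjoint from $\Gamma$.

Take $\varepsilon$ and an open $\mathcal N$ from Lemma 4.2. Shrink $\mathcal N$ so that its elements are tamed by all forms in a fixed convex $C^0$-neighbourhood $\mathcal O$ of $\omega$. Let $(\Omega_s,J_s)$ be given by Proposition 2.1.

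Perturb the family $J_s$ inside $\mathcal N$ to a generic family of $\Omega_s$-compatible structures. By transversality for simple curves [MS, Chapter 3], the pairs consisting of $s\in D$ and a $J_s$-curve of geometric genus $\gamma$ in a class $C$ form a manifold of dimension
$$2(\gamma-1-K\cdot C)+b-1 .$$
The adjunction inequality for $J$-curves gives $2\gamma-2\le C^2+K\cdot C$. Hence every $J_s$-curve satisfies $K\cdot C\le C^2+b-1$. Those of negative square therefore lie in $\Gamma$, and by Lemma 4.2 they satisfy $F\cdot C\ge\varepsilon\|C\|$.

Let $U_1$ and $M$ be given by Proposition 3.2 for this family. Choose an open cone $U$ with $F\in U\subset U_1$, so small that:

- $A\cdot C>0$ whenever $A\in U$, $C\neq0$ and $F\cdot C\ge\varepsilon\|C\|$;
- every integral class in $U$ of norm at most $M$ is proportional to $F$.

i) Let $A\in U\setminus\mathbb RF$ be integral with $\chi(A)\ge1$. By Proposition 3.2 and Theorem 4.1, we have $A=\sum m_iC_i$ with $J_s$-curves $C_i$, for some $s\in D$.

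If $C_i^2\ge0$, then $A\cdot C_i\ge0$ by positivity of intersections. If $C_i^2<0$, then $A\cdot C_i>0$ by the choice of $U$. So Lemma 4.3 applies, for every closed form $\omega'\in\mathcal O$. Taking $\omega'=\omega$ proves i).

ii) Let $\alpha\in U$ with $\alpha^2>0$. For small $\delta>0$ the class $\alpha-\delta[\omega]$ lies in $U$ and has positive square. Approximating it by a rational class, we can write
$$\alpha=\delta[\omega']+\tfrac1nA,$$
with $\omega'\in\mathcal O$ closed, $A\in U$ integral and $A^2>0$. After multiplying $A$ and $n$ by a large integer we have $\chi(A)\ge1$.

By the proof of i), $A$ is represented by disjoint $\omega'$-symplectic surfaces of non-negative square. Inflation along them [M2, Lemma 1.1] gives a path of symplectic forms in the classes $[\omega']+\lambda A$, $\lambda\ge0$. Take $\lambda=1/(n\delta)$ and multiply by $\delta$. ∎

## 5. Applications

For a closed oriented surface $\Sigma$ with components $\Sigma_j$, put $\chi_-(\Sigma):=\sum\max(0,2g(\Sigma_j)-2)$. The generalized Thom problem asks for the minimum of $\chi_-$ over the embedded surfaces in a given class.

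**Corollary 5.1.** *In the situation of Theorem 0.1 suppose that $b_+>1$. For every integral class $A\in U\setminus\mathbb RF$ with $\chi(A)\ge1$,*
$$\min_{[\Sigma]=A}\chi_-(\Sigma)=A^2+K\cdot A .$$

**Proof:** By the adjunction inequality [KM], [OS], every connected embedded surface $S$ satisfies $\chi_-(S)\ge S^2+|K\cdot S|$. For a sphere, this follows after adding a trivial handle. Summing over the components gives the lower bound.

The same inequality shows that $X$ contains no symplectic sphere of non-negative square. So the surface constructed in Section 4 has no spherical component, and it attains the bound by the adjunction formula. ∎

**Corollary 5.2.** *Every closed connected symplectic 4-manifold has, after a deformation of its form, a blow-up $\tilde X$ with the following property. There is an open cone $U\subset H^2(\tilde X,\mathbb R)$, containing a non-zero null class $F$, for which both conclusions of Theorem 0.1 hold.*

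**Proof:** Deform and rescale the form so that its class is integral. There are Lefschetz pencils of arbitrarily high degree [D2], and they can be chosen with irreducible fibres [Sm, §3]. For high degree the genus is at least 2. Blow up the base points and apply Theorem 0.1. ∎

**Corollary 5.3.** *Let $X$ be a Kähler surface with $p_g>0$ and a holomorphic Lefschetz fibration with irreducible fibres of genus at least 2. Near $F$ the symplectic cone of $X$ coincides with $\{\alpha^2>0\}$. In particular it contains an open set of classes, reaching the light cone, which are negative on the fibres and hence contain no form taming the complex structure.*

**Proof:** The first assertion is Theorem 0.1 ii). For $s\in\partial D$ and small $t>0$, the null class $F+ts-\frac12t^2h$ lies in $U$ and is negative on $F$. The nearby classes of positive square give the second assertion. ∎

The last two remarks show that the hypotheses cannot simply be dropped.

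**Remark 5.4.** Part ii) fails in genus one. On the elliptic surface $E(3)$ the only basic classes are $\pm F$. By Taubes' constraints [T1], no class orthogonal to $F$ is symplectic, although such classes of positive square occur arbitrarily close to $F$.

It also fails for reducible fibres. Blow up a point of a regular fibre in an example with $b_+>1$. No class orthogonal to the exceptional sphere is symplectic.

**Remark 5.5.** Part i) does not hold on the whole cone $\{A^2>0,\ K\cdot A>0\}$. Let $X=\Sigma_g\times\Sigma_g$ with $g\ge3$, and let $F_1,F_2$ be the classes of the factors. Choose an integral class $u\in H^1(\Sigma_g)\otimes H^1(\Sigma_g)$ with $u^2=2$, and put
$$A_n:=n(F_1-F_2+u)+F_1+F_2 .$$
Then $A_n^2=2$, $K\cdot A_n=4g-4$ and $\chi(A_n)=(g-2)^2\ge1$.

A symplectic surface in this class would have $\chi_-=4g-2$. It would also map with degree $n+1$ onto one factor, so Kneser's inequality would give $\chi_-\ge(n+1)(2g-2)$. This is impossible for $n\ge2$.
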